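# The exponential rate of the contact process extinction time on inhomogeneous random graphs and configuration models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau_n$ be the extinction time of the contact process on a supercritical rank-one inhomogeneous random graph, Erdős–Rényi graph or configuration model with finite mean degree. We prove that $n^{-1}\log\tau_n$ converges in probability to a constant, for every infection rate. The constant is positive exactly when the process survives on the limiting tree. This settles a problem of Schapira and Valesin for these graphs. Throughout the survival phase we also identify the metastable density and prove the exponential limit law. The main new tool is an inequality comparing extinction probabilities on a graph and on its finite covers.

## 1. Introduction

In the contact process on a finite multigraph $G=(V,E)$, infected vertices recover at rate $1$ and transmit along each edge at rate $\lambda>0$. Write $\xi^A_t$ for the process started from $A$, put $\xi_t=\xi^V_t$, and let $\tau=\inf\{t:\xi_t=\varnothing\}$. The symbols $P_G,E_G$ refer to the process on a fixed graph, while $\mathbb P,\mathbb E$ include the randomness of the graph.

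### Previous results

Can [6] considers i.i.d. weights $w_i$ distributed as $w$, and joins $i,j\le n$ independently with probability $1-e^{-w_iw_j/\ell_n}$, where $\ell_n=\sum_i w_i$. He assumes $w\ge1$, $\mathbb Ew<\infty$, supercriticality and a subexponential tail. He proves that for every $\lambda>0$ there are $c,C>0$ with
$$e^{cn}\le\tau_n\le e^{Cn}\quad\text{with high probability (whp)},$$
and that $\tau_n$ divided by its mean is asymptotically exponential.

Other work determines when such bounds hold. Let $\lambda_1$ be the survival threshold of the limiting Galton–Watson tree.

- One has $\lambda_1=0$ exactly when the offspring law has no exponential moment (Huang–Durrett [11]; Bhamidi–Nam–Nguyen–Sly [3]).
- On the configuration model, $\tau_n=e^{\Theta(n)}$ for $\lambda>\lambda_1$ (Nam–Nguyen–Sly [17]). For random regular graphs this is due to Mourrat–Valesin [16] and Lalley–Su [13]. Cator–Don [7] give explicit lower bounds on the exponent.
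- For $\lambda<\lambda_1$, $\tau_n=e^{o(n)}$ (Jahnel–Lüchtrath–Mönch [12]). The same paper bounds the metastable density above by the survival probability on the tree, and obtains the matching lower bound under an additional condition. For the density on random regular graphs, see [13].
- The exponential limit law holds on random regular graphs for $\lambda>\lambda_1$ [21], and on all connected graphs for $\lambda>\lambda_c(\mathbb Z)$ [19].

Convergence of $n^{-1}\log\tau_n$ to a positive constant is known for boxes of $\mathbb Z^d$ [9, 15] and truncated regular trees [8]. For $\lambda>\lambda_c(\mathbb Z)$, Schapira and Valesin [20] prove it for percolation-type graphs and truncated Galton–Watson trees. Their method decomposes the graph into smaller copies of itself. They name the configuration model and the Erdős–Rényi graph as open cases [20, §1]. To my knowledge the question has remained open, even for random regular graphs.

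### New results

Let $D$ be a nonnegative integer random variable with $0<\mathbb ED<\infty$. Define $D'$ by
$$\mathbb P(D'=k)=(k+1)\mathbb P(D=k+1)/\mathbb ED,$$
and assume $\nu:=\mathbb ED'\in(1,\infty]$. Let $T'$ be the Galton–Watson tree with offspring law $D'$. Let $T$ consist of a root $o$ joined to $D$ independent copies of $T'$.

On either tree, *survival* means that the infection started at the root reaches infinitely many vertices. Almost surely this is equivalent to never dying out (see Section 5). Let $\theta=\theta(\lambda)$ and $\theta'$ be the survival probabilities on $T$ and $T'$, and let $\lambda_1=\inf\{\lambda:\theta(\lambda)>0\}$.

Let $G_n^*$ be a configuration model on $n$ vertices whose empirical degree law and mean degree converge in probability to those of $D$. Call $(G_n)$ **admissible** if $G_n$ is obtained from such a $G_n^*$ by adding or deleting $o_{\mathbb P}(n)$ edges.

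**Theorem 1.** For every $\lambda>0$ there is $\gamma=\gamma(D,\lambda)\in[0,\infty)$ such that the following hold for every admissible sequence.

**(a)** In probability, $\frac1n\log\tau_n\to\gamma$ and $\frac1n\log E_{G_n}\tau\to\gamma$. Moreover,
$$\gamma=\lim_{t\to\infty}\lim_{n\to\infty}-\tfrac1n\log P_{G_n}(\tau\le t),$$
where the inner limit exists in probability.

**(b)** $\gamma>0\iff\theta>0\iff\lambda>\lambda_1$.

**(c)** If $\lambda>\lambda_1$, then $\tau_n/E_{G_n}\tau$ converges in law to a mean-one exponential variable.

**(d)** If $\lambda>\lambda_1$, $t_n\to\infty$ and $\limsup\frac1n\log t_n<\gamma$, then $|\xi_{t_n}|/n\to\theta$ in probability.

**Corollary.** Theorem 1 holds for Can's graph, with $D\sim\mathrm{Poi}(w)$, for every positive weight with $\mathbb Ew<\infty$ and $\mathbb Ew^2>\mathbb Ew$. It also holds for $G(n,d/n)$ with $d>1$, and for random $d$-regular graphs with $d\ge3$.

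Under the hypotheses of [6] we have $\lambda_1=0$. Thus Can's bounds improve to $\tau_n=e^{(\gamma+o(1))n}$, with $\gamma>0$ for all $\lambda>0$.

*Proof of the corollary.* Take $\mathrm{Poi}(\ell_n/2)$ edges whose endpoints are i.i.d. with probabilities $w_i/\ell_n$. Given its degrees, this multigraph is a configuration model. Its degree law converges to $\mathrm{Poi}(w)$, and its mean degree to $\mathbb Ew$. Distinct vertices are joined by independent $\mathrm{Poi}(x_{ij})$ numbers of edges, where $x_{ij}=w_iw_j/\ell_n$. So erasing loops and repeated edges gives Can's graph.

Given the weights, the expected number of erased edges is, for every $K$, at most
$$\max_i w_i+\sum_{i<j}\min(x_{ij},x_{ij}^2)\le\max_iw_i+K^2+2\sum_iw_i1_{\{w_i>K\}}.$$
It is therefore $o(n)$. Constant weights give $G(n,d/n)$ up to $O_{\mathbb P}(1)$ edges. A random regular graph is a configuration model conditioned on an event of probability bounded away from zero. ∎

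A *$k$-lift* of $G$ has vertex set $V\times[k]$, and each edge $uv$ is replaced by the $k$ edges $(u,i)(v,\pi(i))$ for some permutation $\pi$ depending on the edge.

**Theorem 2.** If $\tilde G$ is a $k$-lift of a finite multigraph $G$, then for all $t$
$$P_{\tilde G}(\tau\le t)\le P_G(\tau\le t)^k.$$
Moreover, random regular graphs are asymptotically extremal. For $d\ge3$, as $n\to\infty$ with $dn$ even,
$$\max\{\tfrac1n\log E_G\tau:\ G\text{ is $d$-regular on $n$ vertices}\}\to\gamma(d,\lambda).$$

We obtain no closed formula for $\gamma$. We also do not address the conjecture in [17] that $\tau_n$ is polynomial for all $\lambda<\lambda_1$.

### Method and credit

Sections 3 and 4 show that extinction by a fixed time has an exponential rate. They follow the graph-cover approach to the Bethe approximation due to Vontobel [22] and Ruozzi [18]. Log-supermodularity of non-connection probabilities goes back to van den Berg and Kahn [2]. The first moment computation conditioned on neighbourhood types is in the spirit of [1, 5].

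Sections 5–7 show that slow extinction is no cheaper than fast extinction. Embedded branching processes and sparsity of small sets are familiar tools here [10, 16, 17]. Part (c) uses Mountford's coupling argument [14].

## 2. Preliminaries

We use the graphical construction, with recovery marks of rate $1$ at vertices and arrows of rate $\lambda$ on directed edges. An infection path moves forward in time, may follow arrows, and avoids recovery marks. By time reversal,
$$|\xi_s^A|\overset{d}{=}\#\{v:\text{ there is an infection path from }(v,0)\text{ to }A\times\{s\}\}.\tag{1}$$
Put $p_t(G)=P_G(\tau\le t)$. Independent attempts in successive time intervals give
$$E_G\tau\le t/p_t(G).\tag{2}$$

A vertex set $U$ is *cleared* in a time interval if, during that interval, every vertex of $U$ has a recovery mark and no arrow touches $U$. An infection path that crosses the whole interval then cannot be in $U$ at its end. Clearing is a decreasing event: it is preserved by adding recovery marks and removing arrows. Decreasing events are positively correlated, by Harris' inequality.

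By conditioning and passing to subsequences, we may take the degrees of $G_n^*$ to be deterministic. From now on "whp" refers to the graph. Let $B_r(U)$ be the $r$-neighbourhood of $U$, let $\mathcal C$ be the largest component, and let $\zeta=\mathbb P(|T|=\infty)>0$.

**Lemma 3.** An admissible sequence has the following properties.

**(G1)** It converges locally in probability to $T$. For all $r,\varepsilon$ there is $\delta>0$ such that whp every $U$ with $|U|\le\delta n$ has total degree at most $\varepsilon n$ and satisfies $|B_r(U)|\le\varepsilon n$.

**(G2)** For all $\Delta,\eta>0$ there is $\delta_0>0$ such that whp every set $S$ of at most $\delta_0n$ vertices of degree at most $\Delta$ spans at most $(1+\eta)|S|+o(n)$ edges, uniformly in $S$.

**(G3)** $|\mathcal C|/n\to\zeta$ in probability. For every $\delta>0$ there are $k,R$ such that whp:

- at most $\delta n$ vertices outside $\mathcal C$ lie in components of size at least $k$;
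- $|\mathcal C\setminus B_R(A)|\le\delta n$ for every $A\subset\mathcal C$ with $|A|\ge\delta n$.

*Proof.* (G1) Local convergence of $G_n^*$ is standard [4, §2], and its degrees are uniformly integrable. Also, for every $\Lambda$,
$$|B_r(U)|\le\Lambda|U|+\#\{v:|B_{2r}(v)|>\Lambda\}.$$
This proves (G1) for $G_n^*$. Changing $o(n)$ edges therefore changes $o(n)$ balls of any fixed radius, so (G1) holds for $G_n$.

(G2) In $G_n^*$, a given set of $j\le\delta_0n$ vertices of degree at most $\Delta$ spans at least $(1+\eta)j$ edges with probability at most $2^{\Delta j}(Cj/n)^{(1+\eta)j}$. Summing over sets gives $\sum_{1\le j\le\delta_0n}(C'(j/n)^\eta)^j$, which tends to $0$ for small $\delta_0$. In $G_n$, the vertices of $S$ touched by the modification account for $o(n)$ further edges.

(G3) We use [4, Theorem 2], which applies because $\mathbb P(D\ge3)>0$. It states that for each $\varepsilon>0$ there is $b>0$ with the following property. If a configuration model on $n>1/b$ vertices has $n_i$ vertices of degree $i$, and $\sum_ii|n_i/n-\mathbb P(D=i)|<b$, then its largest component has size within $\varepsilon n$ of $\zeta n$, except with probability $e^{-bn}$.

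Take $\varepsilon<\min(\zeta,\delta)/3$. Condition on a given set of at most $2\eta n$ half-edges being paired among themselves. For small $\eta$, the remaining half-edges form a configuration model satisfying the hypothesis above, and there are at most $e^{bn/2}$ such sets. Hence whp, deleting any $\eta n$ edges of $G_n^*$, or any $\eta n/2$ edges of $G_n$, leaves a component of size at least $(\zeta-\varepsilon)n$.

By local convergence, for large $k$, whp at most $(\zeta+\varepsilon)n$ vertices lie in components of size at least $k$. So the component just found lies in $\mathcal C$, and all assertions except the last follow.

For the last, take a constant $R$ with $R>2|E|/(\eta n)$ whp. For some $j<R$, at most $\eta n/2$ edges leave $B_j(A)$. Delete them. The large component cannot lie in $\mathcal C\setminus B_j(A)$, which has at most $(\zeta+\varepsilon-\delta)n$ vertices. So it lies in $B_j(A)$, and $|\mathcal C\setminus B_R(A)|\le2\varepsilon n$. ∎

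By (G1), there is a function $h(\delta)$, tending to $0$ as $\delta\to0$, such that whp:

**(G4)** There are at most $e^{h(\delta)n}$ vertex sets of size at most $2\delta n$. Each is cleared in a given unit interval with probability at least $e^{-h(\delta)n}$.

## 3. The lift inequality

Fix $t>0$ and divide $[0,t]$ into $m$ equal steps. We define a discrete-time process using two kinds of *arcs*:

- an arc from each vertex to itself, open in a step if that vertex has no recovery mark in the step;
- each directed edge, open in a step if it carries an arrow in the step.

The next infected set consists of the heads of the open arcs whose tails are currently infected. Let $Z(G)=Z_{t,m}(G)$ be the probability that this process, started from $V$, is empty after $m$ steps. For fixed $G$, $Z(G)\to p_t(G)$ as $m\to\infty$.

A nonnegative set function $g$ is *log-supermodular* if $g(A)g(B)\le g(A\cup B)g(A\cap B)$. Products and marginals of such functions are log-supermodular [18, Lemma 3.2]. For $\tilde B\subset I\times[k]$, let $\tilde B^{(i)}$ be the set of elements of $I$ having at least $i$ copies in $\tilde B$.

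**Ruozzi's theorem** [18, Theorem 3.8]. Let $I$ be finite, let $g$ be log-supermodular on subsets of $I\times[k]$, and let $f_1,\dots,f_k$ be nonnegative functions on subsets of $I$. If $g(\tilde B)\le\prod_if_i(\tilde B^{(i)})$ for all $\tilde B$, then
$$\sum_{\tilde B}g(\tilde B)\le\prod_i\sum_Bf_i(B).$$

**Lemma 4.** If $\tilde G$ is a $k$-lift of $G$, then $Z(\tilde G)\le Z(G)^k$.

*Proof.* Let $F_j(A)$ be the probability of extinction within $j$ steps from $A$. It is decreasing in $A$. Conditioning on the set $B$ of open arcs with tail in $A$ gives
$$F_{j+1}(A)=\sum_BQ(A,B)F_j(\operatorname{head}B),\qquad Q(A,B)=\prod_eQ_e(1_{\operatorname{tail}e\in A},1_{e\in B}).$$
Here $Q_e(0,0)=1$, $Q_e(0,1)=0$, $Q_e(1,1)=q_e$ and $Q_e(1,0)=1-q_e$, where $q_e$ is the probability that $e$ is open.

*Each $F_j$ is log-supermodular.* This is clear for $F_0(A)=1_{A=\varnothing}$. Suppose it holds for $F_j$. We have
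$$\operatorname{head}(B\cup B')=\operatorname{head}B\cup\operatorname{head}B',\qquad\operatorname{head}(B\cap B')\subset\operatorname{head}B\cap\operatorname{head}B'.$$
As $F_j$ is decreasing, $B\mapsto F_j(\operatorname{head}B)$ is log-supermodular. Each $Q_e$ is log-supermodular because $Q_e(0,1)=0$. Hence the marginal $F_{j+1}$ is log-supermodular.

Let $\tilde F_j,\tilde Q$ be the corresponding functions for $\tilde G$. We prove by induction that
$$\tilde F_j(\tilde A)\le\prod_{i=1}^kF_j(\tilde A^{(i)})\qquad\text{for all }\tilde A\subset V\times[k].\tag{3}$$
For $j=0$ this is an equality. The $k$ copies of an arc have distinct tails and distinct heads. This has two consequences.

First, $\tilde Q(\tilde A,\tilde B)\le\prod_iQ(\tilde A^{(i)},\tilde B^{(i)})$. Indeed, suppose the left side is nonzero. If $\tilde A$ contains $x$ copies of the tail of $e$ and $\tilde B$ contains $y$ copies of $e$, then $y\le x$, and $e$ contributes $q_e^y(1-q_e)^{x-y}$ to both sides.

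Second, $(\operatorname{head}\tilde B)^{(i)}\supset\operatorname{head}(\tilde B^{(i)})$.

By the induction hypothesis and monotonicity of $F_j$,
$$\tilde Q(\tilde A,\tilde B)\tilde F_j(\operatorname{head}\tilde B)\le\prod_iQ(\tilde A^{(i)},\tilde B^{(i)})\,F_j\big(\operatorname{head}(\tilde B^{(i)})\big).$$
The left side is log-supermodular in $\tilde B$. Ruozzi's theorem now gives (3) for $j+1$. Finally, take $j=m$ and $\tilde A=V\times[k]$. ∎

Letting $m\to\infty$ proves the first assertion of Theorem 2.

Now suppose $G$ has $n$ vertices and degrees at most $\Delta$. Put $\alpha=(1-e^{-t})e^{-2\lambda\Delta t}$. Clearing $U$ in $[0,t]$ shows that
$$X(G)\ge\alpha^{|U|}X(G-U)\qquad\text{for }X\in\{p_t,Z\}.\tag{4}$$
In particular $X(G)\ge\alpha^n$.

**Lemma 5.** Given $\Delta,t,\varepsilon$, for all large $m$ every such $G$ satisfies
$$|\log Z(G)-\log p_t(G)|\le\varepsilon n+\log2.$$

*Proof.* Let $W$ be the set of vertices touched by at least two marks or arrows within a single step. On $G-W$, the discrete and continuous processes agree at the ends of steps.

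Each vertex is in $W$ with probability at most $C/m$, where $C=C(\Delta,t,\lambda)$. These events are independent for pairwise nonadjacent vertices. So for fixed $\delta$ and large $m$,
$$P_G(|W|>\delta n)\le2^n(C/m)^{\delta n/(\Delta+1)}\le\alpha^n/2.$$
For $\{X,Y\}=\{p_t,Z\}$, in either order, it follows that
$$\tfrac12X(G)\le\sum_{|U|\le\delta n}Y(G-U)\le\alpha^{-\delta n}\,Y(G)\sum_{j\le\delta n}\binom nj.$$
Choose $\delta$ small. ∎

## 4. The cost of extinction by a fixed time

**Proposition 6.** For each $t>0$ there is a constant $\gamma_t=\gamma_t(D,\lambda)$ such that $-\frac1n\log p_t(G_n)\to\gamma_t$ in probability for every admissible sequence.

We first fix $t,m,\Delta$ and study $Z$ on multigraphs with degrees at most $\Delta$.

### A spin representation

Number the half-edges at each vertex, and write $a'$ for the partner of a half-edge $a$. Let $\mathcal X=\{0,1\}^{\{0,\dots,m\}}$ be the set of trajectories of a single vertex.

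A *spin* at a vertex $v$ of degree $d$ is a tuple $\sigma_v=(x;y_1,\dots,y_d)\in\mathcal X^{d+1}$. It lists a trajectory for $v$ and a proposed trajectory for the neighbour across each half-edge. Its weight is
$$\psi(\sigma_v)=1_{\{x(0)=1,\ x(m)=0\}}\prod_{j<m}P\big(x(j+1)\mid x(j),y_1(j),\dots,y_d(j)\big)\le1,$$
where $P$ is the one-vertex transition probability of the discrete process. We allow only spins of positive weight. There is at least one for each degree.

The $i$th half-edge at $v$ carries the *label* $(x,y_i)$. An edge is *satisfied* if its two labels are reversals of each other. Vertices update independently given the current state. Hence $Z(G)$ is the sum of $\prod_v\psi(\sigma_v)$ over spin configurations satisfying every edge.

Let $Z^\delta(G)$ be the same sum over configurations with at most $\delta n$ unsatisfied edges. For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon)>0$, independent of $G$, such that
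$$Z^\delta(G)\le e^{\varepsilon n}Z(G).\tag{5}$$
To see this, fix the set $U$ of endpoints of unsatisfied edges and the spins on $U$, and bound their weights by $1$. The remaining sum is at most the probability that the process on $G-U$, with additional infection from the prescribed trajectories on $U$, is empty after $m$ steps. This is at most $Z(G-U)\le\alpha^{-2\delta n}Z(G)$. There are at most $\sum_{j\le2\delta n}\binom nj|\mathcal X|^{(\Delta+1)j}$ choices of $U$ and its spins, which proves (5).

Let $\mu=(\mu_v)$ be a family of probability laws on spins. Let $\mu_a$ be the induced law of the label of $a$, and $\mu_a^{\rm rev}$ the law of its reversal. Writing $\operatorname{Ent}$ for Shannon entropy, define
$$\Phi(G,\mu)=\sum_v\big(\operatorname{Ent}\mu_v+\mu_v(\log\psi)\big)-\frac12\sum_a\operatorname{Ent}\mu_a,$$
$$\operatorname{Def}(G,\mu)=\frac12\sum_a\|\mu_a-\mu_{a'}^{\rm rev}\|_{\rm TV}.$$

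**Lemma 7.** For any $G$ and $\mu$, if $\operatorname{Def}(G,\mu)<\delta(\varepsilon)n$, then $\log Z(G)\ge\Phi(G,\mu)-\varepsilon n$.

*Proof.* By continuity we may assume that $\mu$ has rational entries. Let $k\to\infty$ through multiples of a common denominator. Let $\tilde G$ be a $k$-lift with independent uniform permutations.

Consider spin configurations on $V\times[k]$ whose empirical law on each fibre $\{v\}\times[k]$ is $\mu_v$. Their total weight is
$$\exp\Big(k\sum_v\big(\operatorname{Ent}\mu_v+\mu_v(\log\psi)\big)-o(k)\Big).$$
Fix one such configuration and an edge $\{a,a'\}$. The random permutation arranges the labels above $a'$ uniformly among at most $e^{k\operatorname{Ent}\mu_{a'}}$ sequences. At least one of these sequences leaves only $k\|\mu_a-\mu^{\rm rev}_{a'}\|_{\rm TV}$ copies of the edge unsatisfied. By symmetry between $a$ and $a'$, this outcome has probability at least $e^{-k(\operatorname{Ent}\mu_a+\operatorname{Ent}\mu_{a'})/2}$.

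Thus $\mathbb EZ^{\delta}(\tilde G)\ge e^{k\Phi(G,\mu)-o(k)}$. On the other hand, (5) and Lemma 4 give $Z^\delta(\tilde G)\le e^{\varepsilon kn}Z(G)^k$. ∎

### A matching bound for the configuration model

Define colours recursively, starting from $\chi_0(v)=\deg v$. If $a$ is the $i$th half-edge at $v$, put
$$\chi_r(a)=(\chi_r(v),i),\qquad e_r(a)=(\chi_r(a),\chi_r(a')).$$
Then put
$$\chi_{r+1}(v)=\big(\chi_r(v),(\chi_r(a'))_{a\text{ at }v}\big).$$
There are finitely many possible colours at each level. Note that $e_{r+1}(a)$ determines $\chi_{r+1}(a)$, which in turn determines $e_r(a)$. An *$r$-rule* is a family $\mu$ in which $\mu_v$ is a function of $\chi_{r+1}(v)$.

**Lemma 8.** For every $\delta>0$ there is $R$ such that whp a configuration model $G$ with degrees at most $\Delta$ has, for some $r<R$, an $r$-rule $\mu$ with
$$\operatorname{Def}(G,\mu)<\delta n,\qquad\Phi(G,\mu)\ge\log Z(G)-O(\log n).$$

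*Proof.* Fix $r$ and condition on $(\chi_{r+1}(v))_{v\in V}$. This prescribes the type $e_r(a)$ of every half-edge. The pairing is then uniform among those that match each type $(p,q)$ with the type $(q,p)$. Indeed, any such pairing reproduces $\chi_0,\dots,\chi_{r+1}$, by induction on the level.

The *$r$-profile* of a spin configuration is the $r$-rule given by its empirical spin law on each class of $\chi_{r+1}$. There are $n^{O(1)}$ possible profiles. For a profile $\mu$, let $\pi_a$ be the average of $\mu_b$ over half-edges $b$ with $e_r(b)=e_r(a)$. Let $W_r(\mu)$ be the total weight of the configurations that have profile $\mu$ and satisfy every edge. It vanishes unless $\pi_a=\pi_{a'}^{\rm rev}$ for all $a$.

There are at most $\exp(\sum_v\operatorname{Ent}\mu_v)$ configurations with profile $\mu$, and each has weight $\exp(\sum_v\mu_v(\log\psi))$. Fix one, and consider a type with $N$ half-edges, label counts $N_\ell$ and label law $\pi$.

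- For a type $(p,q)$ with $p\ne q$, all edges to type $(q,p)$ are satisfied with probability at most $\prod_\ell N_\ell!/N!\le n^{O(1)}e^{-N\operatorname{Ent}\pi}$.
- For a type $(p,p)$, Stirling's formula shows that at most $n^{O(1)}\prod_\ell(N_\ell/e)^{N_\ell/2}$ of the $(N-1)!!$ pairings satisfy all edges. The probability is at most $n^{O(1)}e^{-N\operatorname{Ent}\pi/2}$.

By concavity, $\sum_a\operatorname{Ent}\pi_a\ge\sum_a\operatorname{Ent}\mu_a$. Therefore
$$\mathbb E[W_r(\mu)\mid\chi_{r+1}]\le n^{O(1)}e^{\Phi(G,\mu)},$$
and the right side depends only on $\mu$ and $\chi_{r+1}$. By Markov's inequality and a union bound, for fixed $R$, whp
$$W_r(\mu)\le n^{O(1)}e^{\Phi(G,\mu)}\quad\text{for all $r<R$ and all $r$-profiles }\mu.\tag{6}$$

Now take any configuration satisfying every edge. Let $a$ be a uniformly chosen half-edge and $\ell$ its label. The conditional entropies
$$\operatorname{Ent}(\ell\mid e_0(a))\ge\operatorname{Ent}(\ell\mid\chi_1(a))\ge\operatorname{Ent}(\ell\mid e_1(a))\ge\cdots$$
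lie in $[0,2\log|\mathcal X|]$. So for some $r<R$,
$$\operatorname{Ent}(\ell\mid e_r(a))-\operatorname{Ent}(\ell\mid\chi_{r+1}(a))\le2\log|\mathcal X|/R.$$
By Pinsker's and Jensen's inequalities, the $r$-profile $\mu$ of this configuration satisfies
$$\operatorname{Def}(G,\mu)\le\sum_a\|\mu_a-\pi_a\|_{\rm TV}\le\Delta n\sqrt{\log|\mathcal X|/R}.$$
This is less than $\delta n$ for large $R$. Hence $Z(G)$ is at most the sum of $W_r(\mu)$ over the polynomially many pairs $(r,\mu)$ with $\operatorname{Def}(G,\mu)<\delta n$. Apply (6) to the largest term. ∎

### Proof of Proposition 6

First let $G_n$ be a configuration model with degrees at most $\Delta$ and a convergent degree law. Its half-edges are numbered uniformly at random, so by local convergence the frequencies of all colours converge in probability.

Let $G'_N$ be any independent sequence of multigraphs on $N$ vertices, with degrees at most $\Delta$ and the same limiting colour frequencies. We claim that for every $\varepsilon>0$,
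$$\mathbb P\Big(\tfrac1N\log Z(G'_N)\ge\tfrac1n\log Z(G_n)-2\varepsilon\Big)\to1\qquad\text{as }n,N\to\infty.\tag{7}$$
Apply Lemma 8 to $G_n$ with $\delta(\varepsilon)/2$. Extend the resulting rule arbitrarily to colours absent from $G_n$, and use it on $G'_N$. Both $\Phi$ and $\operatorname{Def}$ are sums over vertices of functions of $\chi_{R+1}(v)$, and these functions are bounded uniformly over rules. Their values per vertex on the two graphs therefore differ by $o_{\mathbb P}(1)$. Lemma 7, applied to $G'_N$, gives (7).

If $G'_N$ is also a configuration model, then (7) holds in both directions. The variables $\frac1n\log Z(G_n)$ lie in $[\log\alpha,0]$, so their means form a Cauchy sequence. Taking $N=n$ and an independent copy shows that their variances tend to $0$. So they converge in probability to a constant, which by (7) depends only on the limiting degree law. By Lemma 5, the same holds for $\frac1n\log p_t(G_n)$.

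For a general admissible sequence, split every vertex of $G_n^*$ of degree greater than $\Delta$ into vertices of degree one. This gives a bounded-degree configuration model whose degree law converges, as does its number of vertices divided by $n$. Adding or deleting an edge changes $\log p_t$ by at most $2\lambda t$. An isolated vertex contributes $\log(1-e^{-t})$. So the values of $\log p_t$ on $G_n$ and on the split graph differ by at most
$$C(t,\lambda)\sum_v d_v1_{\{d_v>\Delta\}}+o_{\mathbb P}(n),$$
where $d_v$ are the degrees in $G_n^*$. Let $n\to\infty$ and then $\Delta\to\infty$, using uniform integrability. ∎

Since $\gamma_t$ is nonincreasing in $t$, we may define
$$\gamma=\lim_{t\to\infty}\gamma_t=\inf_t\gamma_t.$$

## 5. Survival on the tree is robust

On $T$ or $T'$, let $N_L$ be the number of vertices at depth $L$ reached from the root by an infection path that stays at depth less than $L$ until its last jump. Survival is the event that $N_L\ge1$ for all $L$.

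At each such vertex, at the earliest such arrival time, *restart* the process inside the subtree of that vertex. Given the tree and the marks used up to depth $L$, the restarts are independent copies of the process on $T'$. This has two consequences.

**(R1)** On $T'$, iterated restarts form a Galton–Watson process with offspring $N_L$. So $\mathbb EN_L>1$ implies $\theta'>0$, and hence $\theta>0$.

**(R2)** If an event has positive probability for the process on $T'$, then almost surely on survival it occurs for some restart, at some depth. This holds on both trees, by Lévy's zero–one law.

**Lemma 9.** If $\theta>0$, then $\theta'>0$.

*Proof.* If $D$ is unbounded, the root of $T'$ has arbitrarily many children with positive probability, and the claim follows by monotonicity.

Suppose $D$ is bounded and $\theta>0=\theta'$. The process on $T-o$ then dies out from every finite set. So on survival, $o$ is infected at arbitrarily large times, and every vertex of $T$ is eventually infected. Generation sizes tend to infinity when $T$ is infinite. Hence the expected number $u_L$ of depth-$L$ vertices ever infected tends to infinity.

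Let $\hat D$ be the size-biased version of $D'$. Let $\hat T$ be a line $(z_i)_{i\in\mathbb Z}$ with, independently at each $z_i$, $\hat D-1$ copies of $T'$ attached. By the many-to-one formula, $u_L$ equals $\mathbb ED\cdot\nu^{L-1}$ times the probability that $z_0$ infects $z_L$ in a modified tree. In that tree, the two half-lines of $\hat T$ starting at $z_0$ and $z_L$, together with their attachments, are replaced by copies of $T'$.

Since $\hat D$ stochastically dominates $D'$, each half-line with its attachments can be coupled to contain a copy of $T'$ with the same root. Thus
$$u_L\le\mathbb ED\cdot\nu^{L-1}\,\mathbb P(z_0\text{ infects }z_L\text{ in }\hat T).$$
We can therefore choose $L$ and $L'$ with $\nu^Lb>1$, where $b$ is the probability that $z_0$ infects $z_L$ in $\hat T$ by a path staying at distance less than $L'$ from $z_0$.

Send the infection directly along the line from $z_{-L'}$ to $z_0$. Continue by $k$ successive translates of this event to $z_{kL}$, and then directly to $z_{kL+L'}$. Given $\hat T$, the probabilities multiply by the strong Markov property. Each is an increasing function of the independent offspring numbers. Harris' inequality and the many-to-one formula on $T'$ give
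$$\mathbb EN_{kL+2L'}\ge\nu^{kL+2L'}\Big(\frac\lambda{1+\lambda}\Big)^{2L'}b^k\longrightarrow\infty\qquad(k\to\infty).$$
By (R1), this contradicts $\theta'=0$. ∎

### Scaffolds

Assume $\theta>0$. On $T'$, for each $M$ there is positive probability that $M$ restarts at a common depth all survive. By (R2), $N_L\to\infty$ almost surely on survival.

Choose $M_0$ with $\mathbb P(\mathrm{Bin}(M_0,\theta'/4)\ge3)\ge1/2$. Then choose $L$ and $\Delta_0$ with
$$\mathbb P(N_L^\circ\ge M_0)\ge\theta'/2.$$
Here $N_L^\circ$ is defined like $N_L$ on $T'$, except that every vertex of the path before the last must have fewer than $\Delta_0$ children.

Consider iterated restarts with offspring $N_L^\circ$. By induction on $j$, they contain a rooted ternary tree of height $j$ with probability at least $\theta'/4$. So they contain an infinite one with at least that probability. Call such an infinite ternary tree of restarts a *scaffold*.

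The *block* of a restart in the scaffold is the union of the vertex sets of the three infection paths leading to its children. It is a subtree of height $L$ whose vertices have degree at most $\Delta_0$. The three child blocks are rooted at distinct vertices at its bottom level.

By (R2), almost surely on survival in $T$, some restart begins a scaffold. Infection paths with bounded degrees cannot explode, so survival implies that the process never dies out. Conversely, a process confined to a finite set dies out.

Also $\mathbb EN_L^\circ\ge M_0\theta'/2>1$. This inequality persists if we impose a large finite time horizon, and then if we slightly decrease $\lambda$. By (R1), the set $\{\lambda:\theta(\lambda)>0\}$ is open, so (compare [10])
$$\theta(\lambda)>0\iff\lambda>\lambda_1.\tag{8}$$

### Deleting a sparse set

In any graph, let $H$ be the subgraph induced by the vertices of degree at most $\Delta$. Call a vertex set $S$ *$r$-closed* in a subgraph if that subgraph has no self-avoiding path of length at most $r$ whose endpoints lie in $S$ and whose interior is nonempty and disjoint from $S$.

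Let $\mathcal E_v=\mathcal E_v(\Delta,r,M,s,\rho)$ be the following local event:

> For every set $S$ that is $r$-closed in $H\cap B_\rho(v)$ and disjoint from $B_r(v)$, infection paths from $(v,0)$ inside $(H\cap B_\rho(v))\setminus S$ reach at least $M$ vertices at time $s$.

**Lemma 10.** Let $\theta>0$ and $\varepsilon>0$. There are $\Delta,r$ such that on $T$ we have $\mathbb P(\mathcal E_o)\ge\theta-\varepsilon$ for every $M$, all $s\ge s_0(M)$ and all $\rho\ge\rho_0(M,s)$.

*Proof.* Choose $\Delta\ge\Delta_0$ and $r\ge4L$ so that, with probability at least $\theta-\varepsilon/2$, there is a scaffold whose first block, and the infection path leading to it from $o$, lie in $H\cap B_r(o)$.

Fix $j$ with $2^j\ge M$. Taking $s$ large and then $\rho$ large, we may also require the following, at a total cost of $\varepsilon/2$ in probability:

- all blocks of generation $j$ start before time $s$;
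- no infection path from $(o,0)$ inside $H$ leaves $B_{\rho-2L}(o)$ by time $s$.

Every block started by time $s$ then lies in $B_\rho(o)$, as do its children.

Let $S$ be as in the definition of $\mathcal E_o$. The first block avoids $S$. If a block started by time $s$ avoids $S$, then at most one of its children meets $S$. Otherwise, in each of two children take a vertex of $S$ nearest to that child's root. The path between these two vertices has length at most $4L$ and a nonempty interior disjoint from $S$, contradicting closedness.

Hence at least $2^j$ blocks of generation $j$ avoid $S$, together with all their ancestors. From each, keep passing to a child that avoids $S$, until time $s$ is reached. These $2^j$ infection paths end in disjoint subtrees, so they occupy distinct vertices at time $s$. ∎

## 6. Every macroscopic infection regains the full density

**Proposition 11.** For every $\delta>0$ there are $s\ge1$ and $c>0$ such that whp $G=G_n$ satisfies:

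1. $P_G(|\xi_s^V|>(\theta+\delta)n)\le e^{-cn}$;
2. $P_G(|\xi_s^A|<(\theta-\delta)n)\le e^{-cn}$ for every $A\subset\mathcal C$ with $|A|\ge\delta n$.

*Proof.* Put $\varepsilon=\delta/8$.

*Concentration.* Fix $\rho$. There is $c>0$ such that whp every family of indicators $Y_v$, each determined by the marks and arrows in $B_\rho(v)$, satisfies
$$P_G\Big(\Big|\sum_v(Y_v-E_GY_v)\Big|>2\varepsilon n\Big)\le e^{-cn}.\tag{9}$$
Indeed, for a large constant $\Lambda$, at most $\varepsilon n$ vertices have $|B_{2\rho}(v)|>\Lambda$. The other vertices can be split greedily into $\Lambda$ classes, within each of which the $\rho$-balls are disjoint. Apply Hoeffding's inequality to each class.

*Part 1.* Let $Y_v$ indicate that some infection path from $(v,0)$ reaches distance $\rho$ from $v$, or stays in $B_\rho(v)$ until time $s$. On $T$, this has probability at most $\theta+\varepsilon$ for a suitable $\rho$ and all large $s$. Now use (1), local convergence and (9).

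*Part 2.* We may assume $\theta>0$. Take $\Delta,r$ from Lemma 10.

We first show that there is $\delta_1\in(0,\varepsilon)$ with the following property whp: for every $U$ with $|U|\le2\delta_1n$, there is a set $S\supset U\cap H$ that is $r$-closed in $H$ and satisfies $|B_r(S)|\le\varepsilon n$.

Start from $S=U\cap H$, and repeatedly add the interior of a path that violates closedness. Each addition brings fewer than $r$ vertices, and at least one more edge than vertices. After $j$ additions, $|S|\le|U|+jr$ and $S$ spans at least $|S|-|U|+j$ edges. By (G2) with $\eta=1/(2r)$, we have $j\le3|U|+o(n)$ as long as $|S|\le\delta_0n$. For small $\delta_1$ the procedure therefore stops with $|S|\le9r\delta_1n$. Now (G1) gives the bound on $B_r(S)$.

Next choose constants in the following order.

- Take $k,R$ from (G3), applied with $\delta_1$.
- Take $\Lambda$ so that whp at most $\delta_1n$ vertices have $|B_{2R}(v)|>\Lambda$.
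- Let $p>0$ be a lower bound for the probability that an infection path runs along a given graph path of length at most $R$, from one end at time $0$ to the other end at time $1$.
- Take $M\ge k$ with $(1-p)^{M/\Lambda}\le\varepsilon$.
- Take $s$ and $\rho$ so that Part 1 holds and Lemma 10 applies to $\mathcal E_v=\mathcal E_v(\Delta,r,M,s-1,\rho)$.

Given $A$, construct $S$ from
$$U=(\mathcal C\setminus B_R(A))\cup\{v:|B_{2R}(v)|>\Lambda\}.$$
By local convergence, whp $\sum_vP_G(\mathcal E_v)\ge(\theta-2\varepsilon)n$. Vertices outside $\mathcal C$ contribute at most $\varepsilon n$ to this sum, because $M\ge k$. Vertices of $B_r(S)$ also contribute at most $\varepsilon n$.

Let $v\in\mathcal C\setminus B_r(S)$. On $\mathcal E_v$, paths from $(v,0)$ inside $B_\rho(v)$ reach $M$ vertices of $\mathcal C\setminus U$ at time $s-1$. At least $M/\Lambda$ of these have disjoint $R$-balls, and each of these balls meets $A$. So with conditional probability at least $1-\varepsilon$, one of the paths extends to $A\times\{s\}$.

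Let $Y_v$ indicate that there is an infection path from $(v,0)$ to $A\times\{s\}$ inside $B_{\rho+R}(v)$. We have shown that $\sum_vE_GY_v\ge(\theta-5\varepsilon)n$, simultaneously for all $A$. Conclude by (1) and (9). ∎

## 7. Proofs of the theorems

### Upper bound, and the case $\theta=0$

By (2) and Proposition 6, for every $\varepsilon>0$, whp $E_{G_n}\tau\le e^{(\gamma+\varepsilon)n}$. Markov's inequality gives the corresponding upper bound on $\tau_n$.

If $\theta=0$, Proposition 11(1) and (G4) give $p_{s+1}(G_n)\ge\frac12e^{-h(\delta)n}$ whp. Since $\delta$ is arbitrary, $\gamma=0$. Also, $\tau_n$ is at least the first recovery time of a fixed vertex. This proves (a) when $\theta=0$.

### Positivity

From now on assume $\theta>0$. Fix $\delta<\theta/2$ and take $s,c$ from Proposition 11. Write $h=h(\delta)$ and $G=G_n$. Let
$$J=\min\{j:|\xi_{js}\cap\mathcal C|<\delta n\}.$$
Whp $J\ge1$, because $\zeta\ge\theta$.

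Call the interval $[is,(i+1)s]$ *step $i$*. Step $i$ is *good* if both of the following hold:

- $|\xi_{(i+1)s}\cap\mathcal C|\ge(\theta-\delta)n$;
- the process restarted from $V$ at time $is$ has at most $(\theta+\delta)n$ infected vertices at time $(i+1)s$.

Otherwise the step is *bad*. On $\{i<J\}$, the conditional probability given the past that step $i$ is bad is at most $2e^{-cn}$.

Step $J-1$ is always bad. So for every $N$,
$$p_{Ns}(G)\le P_G(J\le N)\le2Ne^{-cn}.$$
Hence $\gamma_{Ns}\ge c$ for all $N$, and $\gamma\ge c>0$. Together with (8) and the case $\theta=0$, this proves (b).

### The matching lower bound

Proposition 11 with $A=\mathcal C$ shows that $|\xi_s\setminus\mathcal C|\le2\delta n$ with probability at least $1/2$. By (G4),
$$p_{s+1}(G-\mathcal C)\ge\tfrac12e^{-hn}.\tag{10}$$

Fix an integer $K>\gamma/c$ and put $t=Ks+1$. On $\{J\le N\}$, at least one of the following occurs:

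1. step $0$ is bad;
2. some $K$ consecutive steps with indices less than $J$ are all bad;
3. some step $i$ with $J-K\le i<J$ is good.

The first two have total probability at most $2e^{-cn}+N(2e^{-cn})^K$.

In the third case, let $U_1$ be the set of vertices infected at time $(i+1)s$ in the process restarted from $V$ at time $is$, but not in $\xi$. Let $U_2=\xi_{Js}\cap\mathcal C$. Both sets have size at most $2\delta n$. With $j=J$, the following event occurs:

> Every infection path in $\mathcal C$ from time $is$ to time $js$ meets $U_1\times\{(i+1)s\}$ or $U_2\times\{js\}$.

For deterministic $i,j,U_1,U_2$ this event is decreasing. Intersect it with the clearing of $U_1$ and $U_2$ in the unit intervals ending at $(i+1)s$ and $js$ respectively. Then no infection path in $\mathcal C$ crosses $[is,js]$, an interval of length at most $t$. By Harris' inequality, (G4) and (10), the displayed event has probability at most
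$$e^{2hn}p_t(\mathcal C)=e^{2hn}\frac{p_t(G)}{p_t(G-\mathcal C)}\le2e^{3hn}p_t(G).$$

There are at most $NKe^{2hn}$ choices of $i,j,U_1,U_2$. Since $t$ is fixed and $\gamma_t\ge\gamma$, Proposition 6 gives $p_t(G)\le e^{-(\gamma-\delta)n}$ whp. Therefore whp
$$P_G(J\le N)\le2e^{-cn}+N(2e^{-cn})^K+2NKe^{(5h+\delta-\gamma)n}.\tag{11}$$

Given $\varepsilon\in(0,\gamma)$, choose $\delta$ so small that $5h(\delta)+\delta<\varepsilon$, and take $N=\lceil e^{(\gamma-\varepsilon)n}\rceil$. The right side of (11) tends to $0$. On $\{J>N\}$ we have $\tau>N$. This gives the lower bounds on both $\tau_n$ and $E_{G_n}\tau$, and completes (a).

### The density

With the same $N$, step $N-1$ is good with probability tending to $1$. So $|\xi_{Ns}|\ge(\theta-\delta)n$ with probability tending to $1$. By Proposition 11, also $|\xi_s|\le(\theta+\delta)n$ with probability tending to $1$.

The variable $|\xi_u|$ is stochastically decreasing in $u$. For small $\varepsilon$, we have $s\le t_n\le Ns$ for all large $n$. Since $\delta$ can be taken arbitrarily small, (d) follows.

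### The exponential law

Choose $\delta$ with $0<3h<\gamma$. We claim that whp, for every $A\subset V$,
$$P_G\big(\xi^A_{s+1}\in\{\varnothing,\xi^V_{s+1}\}\big)\ge\tfrac12e^{-2hn}.$$
If $|A\cap\mathcal C|<\delta n$, clear $A\cap\mathcal C$ in $[0,1]$ and use (10). Otherwise, Proposition 11 gives $|\xi_s^V\setminus\xi_s^A|\le2\delta n$ with probability at least $1/2$. Clearing this difference in $[s,s+1]$ makes the two processes equal. This proves the claim.

Extinction and agreement both persist once they occur. Iterating the claim and using monotonicity gives, with $a_n=e^{3hn}=o(E_G\tau)$,
$$\max_AP_G\big(\xi^A_{a_n}\notin\{\varnothing,\xi^V_{a_n}\}\big)\to0.$$
Now compare $\xi$ with the process restarted from $V$ at time $x$. For all $x\ge0$ and $y\ge a_n$,
$$0\le P_G(\tau>x)P_G(\tau>y)-P_G(\tau>x+y)\le P_G(x<\tau\le x+a_n)+o(1).$$

The left inequality and Markov's inequality give $P_G(\tau>2jE_G\tau)\le2^{-j}$. So $\tau/E_G\tau$ is uniformly integrable.

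Consider any sequence of graphs satisfying the whp properties used above. Every subsequential limit law of $\tau/E_G\tau$ has mean $1$. Since $a_n=o(E_G\tau)$, its tail function $F$ satisfies $F(x+y)=F(x)F(y)$ whenever $x,y,x+y$ are positive continuity points. The limit law is therefore exponential with mean $1$. This proves (c) and completes Theorem 1. ∎

### End of the proof of Theorem 2

Fix a $d$-regular graph $G$ on $n$ vertices. Its uniform random $k$-lifts converge locally in probability to the $d$-regular tree as $k\to\infty$. With uniformly numbered half-edges, they have the same limiting colour frequencies as the $d$-regular configuration model $G_N^*$. By Lemma 4 and (7),
$$\tfrac1n\log Z_{t,m}(G)\ge\lim_{N\to\infty}\tfrac1N\log Z_{t,m}(G_N^*).$$
Let $m\to\infty$ and use Lemma 5. This gives $p_t(G)\ge e^{-\gamma_tn}$. By (2), $E_G\tau\le te^{\gamma_tn}$ for every $t$ and every $d$-regular $G$.

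The upper limit of the maximum in Theorem 2 is therefore at most $\gamma(d,\lambda)$. Random regular graphs attain this value, by Theorem 1(a). ∎
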